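# Global solutions for two dimensional interfacial waves with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interface between two incompressible, irrotational perfect fluids of arbitrary densities, which fill the plane and move under the action of surface tension. We prove that small localized perturbations of the flat interface at rest generate global solutions, which decay at the linear rate. The asymptotic expansion of these solutions contains a logarithmic phase proportional to $1-2A^2$, where $A$ is the Atwood number. The main step is a Sobolev estimate. Following an idea of Alazard and Delort, we solve the normal form equation only for a part of the quadratic terms, selected by the energy inequality. We take as energy the Hessian of the Hamiltonian, and we let the part to be removed depend on time.

# Introduction

## 1. Description of the main results

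Consider two perfect fluids occupying at time $t$ the domains
$$\Omega_\pm(t)=\{(x,y)\in\mathbb R^2\,;\ \pm(y-\eta(t,x))>0\}.$$
Their densities $\rho_\pm\ge0$ are normalized by $\rho_++\rho_-=1$, and $A=\rho_--\rho_+\in[-1,1]$ is the Atwood number. The velocities are square integrable gradients of harmonic potentials $\phi_\pm$. We neglect gravity and set the surface tension equal to one. On the interface, the equations of motion are
$$
\begin{aligned}
&\partial_t\eta=\partial_y\phi_\pm-\partial_x\eta\,\partial_x\phi_\pm,\\
&\rho_-\Big(\partial_t\phi_-+\tfrac12|\nabla\phi_-|^2\Big)-\rho_+\Big(\partial_t\phi_++\tfrac12|\nabla\phi_+|^2\Big)=\partial_x\Big(\frac{\partial_x\eta}{\sqrt{1+(\partial_x\eta)^2}}\Big).
\end{aligned}\tag{1}
$$
For $A=0$ this is the vortex sheet with surface tension. For $A=\pm1$ it is the capillary water waves system.

When both densities are positive, the Kelvin–Helmholtz instability makes the problem without surface tension ill-posed in Sobolev spaces (see Ebin [Eb]). With surface tension, local well-posedness was proved in various settings by Ambrose [Am], Cheng–Coutand–Shkoller [CCS], Shatah–Zeng [SZ] and Lannes [La]. On longer time scales, Murgante–Roulley–Scrobogna [MRS] obtained almost global existence near circular vortex sheets, for almost all Weber numbers below a threshold.

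Global results are known for a single fluid. In two dimensions they are due to Alazard–Delort [AD1, AD2] and Ionescu–Pusateri [IP1] for gravity waves, and to Ifrim–Tataru [IT] and Ionescu–Pusateri [IP2] for capillary waves. For three dimensional waves with surface tension, see Germain–Masmoudi–Shatah [GMS] and Deng–Ionescu–Pausader–Pusateri [DIPP]. To our knowledge, the global stability of the flat interface for (1) has remained open for every $A\in(-1,1)$.

We prove it for all $A\in[-1,1]$, with uniform constants. Set
$$\psi=(\rho_-\phi_--\rho_+\phi_+)|_{y=\eta},\qquad u=|D|\eta+i|D|^{1/2}\psi,\qquad D=-i\partial_x .$$
Our main result, Theorem 1.5, has the following consequence. *If the Cauchy data $(\eta,\psi)$ are small enough in the Schwartz class, the solution of (1) is global and $\|u(t)\|_{L^\infty}=O(t^{-1/2})$. Moreover, for some function $\alpha$,*
$$\widehat u(t,\xi)=\alpha(\xi)\exp\Big(-it|\xi|^{3/2}-i\,\frac{1-2A^2}{24\pi}\,\xi^2|\alpha(\xi)|^2\log t\Big)+o_{L^2}(1).$$
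Thus nonzero small solutions scatter linearly exactly when the density ratio is $3\pm2\sqrt2$.

The closest earlier works are [IT] and [IP2], which treat $A=\pm1$. The first uses holomorphic coordinates, and the second paralinearizes the Dirichlet–Neumann operator. With two fluids, the two conformal maps parametrize the interface differently, and the velocity jump produces additional cubic terms. Our proof uses neither tool. It requires three derivatives of $u$ in $L^2$, instead of nine. Our low frequency assumption is of the same kind as in [IT], and is stronger than the one in [IP2].

## 2. The normal forms method

In a quasi-linear equation, the normal form of Shatah [Sh] loses derivatives. Alazard and Delort [AD1] avoid this loss by removing only that part of the quadratic terms which contributes to the energy. They bound the errors by two factors in Hölder norms, so that a decay rate $t^{-1/2}$ allows only slow growth of the Sobolev norms. The modified energy method of Hunter–Ifrim–Tataru–Wong [HITW] is closely related. We apply this idea as follows.

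• **Choice of the energy.** The Hessian of the Hamiltonian is an energy for the linearized equation. We apply it to $\partial_t^2u$ and to $Zu$, where
$$Z=\tfrac32t\partial_t+x\partial_x .$$
The use of time derivatives to recover space regularity is classical (see Kato [Ka]). The use of a single scaling field comes from [IP1].

• **The part to be removed.** Let $\mu$ and $\lambda$ be the smallest and largest frequencies in a cubic interaction. The cubic term in the time derivative of the energy has a symbol of size $(\mu/\lambda)^{1/2}$. If $\lambda/\mu\ge t$, this factor supplies the missing decay $t^{-1/2}$, and we keep the term. If $\lambda/\mu\le t$, we remove it by a normal form. The quartic errors lose no derivative. The errors of higher degree lose a factor $(\lambda/\mu)^{1/2}\le t^{1/2}$, which their faster decay compensates. A different partial normal form, based on the size of the resonance function, is used in [DIPP].

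• **Low frequencies and decay.** Here derivative losses do not matter, and we use the full normal form, as in [IT]. The sharp decay follows from an ordinary differential equation for the profile, in the spirit of Hayashi–Naumkin [HN] and [AD2, IP2].

# Chapter 1. Statement of the main results

## 1.1. Hamiltonian formulation and notations

The kinetic energy is
$$\mathcal K(\eta,\psi)=\min\Big\{\frac12\sum_\pm\rho_\pm\int_{\Omega_\pm}|\nabla\phi_\pm|^2\ ;\ (\rho_-\phi_--\rho_+\phi_+)|_{y=\eta}=\psi\Big\}.\tag{1.1}$$
Indeed, the Euler–Lagrange equations state that the potentials are harmonic and have the same normal derivative. By Benjamin and Bridges [BB], system (1) is equivalent to
$$\partial_t\eta=\frac{\delta H}{\delta\psi},\qquad\partial_t\psi=-\frac{\delta H}{\delta\eta},\qquad H=\mathcal K+\int\big(\sqrt{1+(\partial_x\eta)^2}-1\big)\,dx.\tag{1.2}$$
We regard $H$ as a function of $u$, and use the scalar product $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. Linearity always means linearity over $\mathbb R$. Write $\nabla H(u)=u+F(u)$, $\Lambda=|D|^{3/2}$ and $\mathcal L=\partial_t+i\Lambda$. Then (1.2) becomes
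$$\mathcal Lu=-i\Lambda F(u).\tag{1.3}$$
The map $F$ commutes with translations and dilations. By a *solution* on a compact interval we mean a solution of (1.3) in $L^\infty H^3\cap C^0H^{5/2}$. Time derivatives are also denoted by dots.

Let $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$. Fix a smooth even function $\chi$, supported in $[-2,2]$ and equal to one on $[-1,1]$. For $\lambda\in2^{\mathbb Z}$, set $P_\lambda=\chi(D/\lambda)-\chi(2D/\lambda)$ and $f_\lambda=P_\lambda f$. Introduce the weights
$$\ell(\lambda)=\max(\lambda,\lambda^{-1}),\qquad\omega(\lambda)=\min(\lambda^{3/5},\lambda^{-17/10}).$$
The two norms in our main statement are
$$\|f\|_Y=\|f\|_2+\||D|^{-9/10}f\|_2,\qquad\|f\|_{\mathcal D}=\sup_\lambda\omega(\lambda)^{-1}\|f_\lambda\|_\infty .$$
The second one controls $\|f\|_{W^{1,\infty}}$ for $f\in L^2$. In the proofs we also use
$$\|f\|_W=\sup_\lambda\ell(\lambda)^{1/5}\|f_\lambda\|_\infty,\qquad|f|_p=\sum_\lambda\lambda^{-1/2}\|f_\lambda\|_p,$$
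and the inhomogeneous Besov spaces $X=B^{2/5}_{12,\infty}$ and $X_1=B^{19/10}_{12,\infty}$. Notice that
$$\|f\|_W+\|\partial_xf\|_W+|f|_\infty\lesssim\|f\|_{\mathcal D},\qquad|f|_2\lesssim\|f\|_Y.$$
Moreover $X\subset C^{19/60}$, $H^{5/2}\subset X_1\subset C^{17/10}$, and $\Lambda$ maps $X_1$ to $X$. All constants are independent of $A$.

## 1.2. Main estimates and global existence

We prescribe the data at $t=1$, and assume that $u(1)=u_0$ satisfies
$$\|u_0\|_{H^3}+\|u_0\|_Y+\|x\partial_xu_0\|_Y\le\varepsilon.\tag{1.4}$$
The left hand side is finite whenever $\eta$ and $\psi$ are Schwartz functions. No moment has to vanish.

The following local result is proved in Appendix A.3.

**Proposition 1.1.** *There are $c_0,C_0>0$ with the following properties.*

*i) For data $u_0\in H^3$ with $\|u_0\|_{X_1}\le c_0$, there is a unique solution on a time interval whose length depends only on $\|u_0\|_{H^3}$. It satisfies $\|u(t)\|_{H^3}\le C_0\|u_0\|_{H^3}$.*

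*ii) Let $u$ be a solution on $[1,T]$ satisfying (1.4) and $\|u(t)\|_{X_1}\le c_0$. Then $u$ and $Zu$ belong to $L^\infty([1,T];Y)$, with norms $O(\varepsilon)$ for $t\le2$. The function $v=Zu$ solves*
$$\mathcal Lv=-i\Lambda F'(u)v.\tag{1.5}$$

**Assumption 1.2.** The function $u$ is a solution on $[1,T]$ with data satisfying (1.4). For a small enough number $\varepsilon_1\in[\varepsilon,\sqrt\varepsilon]$,
$$\|u(t)\|_{\mathcal D}\le\varepsilon_1t^{-1/2},\qquad\|u(t)\|_{H^3}\le\varepsilon_1t^{1/100}.\tag{1.6}$$

In the next two statements, $C$ does not depend on $T,\varepsilon,\varepsilon_1$.

**Theorem 1.3 (Sobolev estimates).** *Under Assumption 1.2, with $\delta=C\varepsilon_1$,*
$$\|u(t)\|_{H^3}+\|u(t)\|_Y+\|Zu(t)\|_Y\le C\varepsilon t^{\delta}.\tag{1.7}$$

**Theorem 1.4 ($L^\infty$ estimates).** *Under Assumption 1.2,*
$$\|u(t)\|_{\mathcal D}\le C\varepsilon t^{-1/2}.\tag{1.8}$$

To state the main result, set
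$$\xi_*=\frac{4x|x|}{9t^2},\qquad\Psi=\frac{4|x|^3}{27t^2},\qquad\beta(\xi)=\sqrt{\frac2{3\pi}}\,|\xi|^{1/4},\qquad\gamma=\frac{1-2A^2}{24\pi}.$$

**Theorem 1.5.** *There is $\varepsilon_0>0$ such that, for every $A\in[-1,1]$ and all data satisfying (1.4) with $\varepsilon\le\varepsilon_0$, equation (1.3) has a unique solution on $[1,+\infty)$. It satisfies (1.8), and (1.7) with $\delta=O(\varepsilon)$.*

*Moreover, there is a continuous function $\alpha$, with $|\xi|^{1/4}|\alpha(\xi)|\lesssim\varepsilon\,\omega(|\xi|)$, such that, as $t\to+\infty$ and uniformly in $x$,*
$$u(t,x)=\frac{\beta(\xi_*)\alpha(\xi_*)}{\sqrt t}\exp\Big(i\Psi-\frac{i\pi}4-i\gamma\,\xi_*^2|\alpha(\xi_*)|^2\log t\Big)+o(t^{-1/2}).\tag{1.9}$$
*One also has*
$$\big\|e^{it|\xi|^{3/2}}\widehat u(t)-e^{-i\gamma\xi^2|\alpha|^2\log t}\alpha\big\|_2\to0,\qquad\|\alpha\|_2^2=4\pi H(u_0).\tag{1.10}$$

*Remarks.* i) If $u_0\ne0$, then $\alpha\neq0$. Hence the decay rate is optimal, and $e^{it\Lambda}u(t)$ converges in $L^2$ if and only if $A^2=1/2$.

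ii) Gravity would add $Ag\eta$ to the second equation of (1). For equal densities, the theorem therefore holds with gravity as well.

*Proof of global existence, given Theorems 1.3 and 1.4.* Take $\varepsilon_1=K\varepsilon$, with $K$ large compared with $C$ and $CC_0$, and then take $\varepsilon$ small. One has $\|f\|_{\mathcal D}\lesssim\|f\|_{H^{5/2}}+\|f\|_Y$, and $\dot u\in L^\infty Y$ by (1.3). So $u$ is continuous for the norm $\mathcal D$, and (1.6) holds near $t=1$.

Suppose that (1.6) holds on $[1,T]$. Then (1.7) and (1.8) hold, and $\|u(T)\|_{X_1}\le c_0$ by (3.8) below. Proposition 1.1 and the continuity just noted extend the solution, together with (1.6), beyond $T$. The local existence time is bounded below when $T$ is bounded. Thus (1.6) holds for all times. ∎

The expansions (1.9) and (1.10) are proved in Section 4.3.

# Chapter 2. Estimates for the Hamiltonian

## 2.1. Taylor expansion

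Set $q=\operatorname{Im}u$ and $h=\partial_x\eta=\mathcal H\operatorname{Re}u$, where $\mathcal H=\partial_x|D|^{-1}$. For $z<0$, define
$$\varphi_-=\sqrt{\rho_-}\,\phi_-(x,\eta+z),\qquad\varphi_+=-\sqrt{\rho_+}\,\phi_+(x,\eta-z),$$
$$\varphi=(\varphi_1,\varphi_2)=(\sqrt{\rho_-}\varphi_-+\sqrt{\rho_+}\varphi_+,\ \sqrt{\rho_+}\varphi_--\sqrt{\rho_-}\varphi_+).$$
Then (1.1) reads
$$\mathcal K=\min_{\varphi_1|_{z=0}=\psi}\frac12\iint|\partial_x\varphi-hJ\partial_z\varphi|^2+|\partial_z\varphi|^2,\qquad J=\begin{pmatrix}A&\sqrt{1-A^2}\\ \sqrt{1-A^2}&-A\end{pmatrix}.$$
This remains true when one density vanishes, since the minimizer then has $\nabla\varphi_2=0$. The integrand is the quadratic form of the matrix $1+M$ applied to $\nabla\varphi=(\partial_x\varphi,\partial_z\varphi)$, where
$$M=hM_1+h^2M_2,\qquad M_1=-\begin{pmatrix}0&J\\J&0\end{pmatrix},\qquad M_2=\begin{pmatrix}0&0\\0&I_2\end{pmatrix}.$$

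Let $\mathfrak h=L^2(\mathbb R_-;\mathbb R^4)$. Denote by $\mathbb P$ the orthogonal projection of $L^2(\mathbb R;\mathfrak h)$ onto the gradients $\nabla\varphi$ with $\varphi_1|_{z=0}=0$. The operator
$$Eq=\nabla\big(e^{z|D|}|D|^{-1/2}q,\,0\big)$$
is an isometry, and $\mathbb PE=0$. Its symbol is $E(\xi)=|\xi|^{1/2}e^{z|\xi|}(i\operatorname{sgn}\xi,0,1,0)$.

The projection $\mathbb P$ is obtained by differentiating, once in each variable, the Dirichlet and Neumann Green functions
$$\frac1{2|\xi|}\big(e^{-|\xi||z-z'|}\mp e^{|\xi|(z+z')}\big).$$
Consequently $\mathbb P=M_2+\mathbb P_1$, where the symbol $\mathbb P_1(\xi)$ is an integral operator in $z$ whose kernel $k$ satisfies
$$|(\xi\partial_\xi)^jk(\xi,z,z')|\le C_j|\xi|e^{-|\xi||z-z'|/2}.\tag{2.1}$$

Mikhlin's theorem for Hilbert spaces [BL, Theorem 6.1.6] states that an operator valued symbol $m$ with $\|m(\xi)\|+\|\xi m'(\xi)\|$ bounded defines a bounded operator on $L^p$, $1<p<\infty$. By Schur's lemma it applies to $\mathbb P$, and it applies also to $E$, $E^*$ and $\mathcal H$. These operators are therefore bounded on the scalar or $\mathfrak h$-valued versions of $H^s$, $X$ and $X_1$.

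For $h$ small in $L^\infty$, the minimizing gradient is $\Xi=(1+\mathbb PM)^{-1}Eq$. Hence
$$\mathcal K=\frac12\|q\|_2^2+\frac12\sum_{j\ge0}(-1)^j\langle M(\mathbb PM)^jEq,Eq\rangle,\tag{2.2}$$
$$F(u)=-\mathcal H\Big[\frac h{\sqrt{1+h^2}}-h+\frac12\big((M_1+2hM_2)\Xi,\Xi\big)_{\mathfrak h}\Big]+iE^*M\Xi.\tag{2.3}$$
We expand
$$H=\tfrac12\|u\|_2^2+\sum_{n\ge3}\tfrac1nH_n(u,\dots,u),\qquad F=\sum_{n\ge2}F_n(u,\dots,u),$$
where the forms $H_n$ are symmetric and $\langle F_n(u_1,\dots,u_n),v\rangle=H_{n+1}(u_1,\dots,u_n,v)$. We set $G(u)=F(u)-F_2(u,u)$. By (2.2) and an integration by parts,
$$\tfrac13H_3(u,u,u)=\frac A2\int\eta\big((\partial_x\psi)^2-(|D|\psi)^2\big)dx,\tag{2.4}$$
$$\tfrac14H_4(u,u,u,u)=-\frac18\int h^4+\frac12\langle h^2M_2Eq,Eq\rangle-\frac12\|\mathbb P(hM_1Eq)\|_2^2.\tag{2.5}$$

The function $H$ is real, and invariant under $u\mapsto\bar u$ and under $u(x)\mapsto u(-x)$. It follows that the symbols of $H_n$ and $F_n$, in the variables $u^+=u$ and $u^-=\bar u$, are real and even. They are homogeneous of degree zero.

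## 2.2. Tame estimates

**Proposition 2.1.** *Let $\mathcal B$ be $X$, $X_1$, or $H^s$ with $0\le s\le3$. For $n\ge2$,*
$$\|F_n(v,u_2,\dots,u_n)\|_2\le C^n\|v\|_2\prod_{j\ge2}\|u_j\|_X,\tag{2.6}$$
$$\|F_n(u_1,\dots,u_n)\|_{\mathcal B}\le C^n\sum_j\|u_j\|_{\mathcal B}\prod_{i\ne j}\|u_i\|_X.\tag{2.7}$$
*Moreover, for $f,g\in L^2$,*
$$\|F_3(v,f,g)\|_2\lesssim\|v\|_2\|f\|_W\|g\|_W.\tag{2.8}$$

*Proof.* By (2.3), $F_n$ is a linear combination of expressions built from $n-1$ pointwise products and $O(n)$ applications of $\mathcal H,E,E^*,\mathbb P,M_1,M_2$. The absolute values of the coefficients have a sum at most $C^n$.

The space $X$ is an algebra contained in $L^\infty$, and
$$\|fg\|_{\mathcal B}\lesssim\|f\|_{\mathcal B}\|g\|_\infty+\|f\|_\infty\|g\|_{\mathcal B}.$$
The paraproduct proof of this rule [BCD, Chapter 2] applies to Hilbert valued functions. This gives (2.7) by induction on the expression. For (2.6), at each product we put the factor containing $v$ in $L^2$ and the other one in $X$.

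To prove (2.8), we bound the polarization of (2.5) with any two arguments in $L^2$ and the other two in $W$. The operators $P_\lambda\mathcal H$, $P_\lambda E$ and $P_\lambda\mathbb P$ have uniformly integrable kernels. Thus the $W$ norm of an argument controls the corresponding $h$ and $Eq$ in $C^{1/5}$. Hölder's inequality then covers every case except one: in the last term of (2.5), both $L^2$ arguments may lie on the same side of $\mathbb P$. That side is in $L^1(\mathbb R;\mathfrak h)$, so it suffices to show that
$$\|\mathbb P_1(hM_1Eq)\|_{L^\infty(\mathbb R;\mathfrak h)}\lesssim\|h\|_W\|q\|_W .$$

Put $b=hM_1Eq$. The frequencies $\mu\ge1$ are summable because $b\in C^{1/5}$. For $\mu<1$, (2.1) and Young's inequality in $z$ give
$$\|P_\mu\mathbb P_1b\|_{L^2_zL^\infty_x}\lesssim\mu^{1/10}\|b\|_{L^{5/3}_zL^\infty_x}\lesssim\mu^{1/10}\|h\|_\infty\sum_\lambda\lambda^{-1/10}\|q_\lambda\|_\infty .$$
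Summing over $\mu<1$ completes the proof. ∎

## 2.3. The Hessian as an energy

**Lemma 2.2.** *Let $Q(t)$ be a $C^1$ family of bounded symmetric operators on $L^2$. Let $\Gamma\in W^{1,\infty}_tL^2$ and $v\in L^\infty_tL^2$ satisfy $\partial_tv=-i\Lambda(Qv+\Gamma)$. Then, in the sense of distributions,*
$$\frac d{dt}\Big(\frac12\langle Qv,v\rangle+\langle\Gamma,v\rangle\Big)=\frac12\langle\dot Qv,v\rangle+\langle\dot\Gamma,v\rangle.\tag{2.9}$$

*Proof.* Denote mollification in time by a subscript $\kappa$, and set $r^\kappa=(Qv)_\kappa-Qv_\kappa$. By Friedrichs' lemma, $r^\kappa\to0$ in $H^1_{\rm loc}L^2$. The function $p=Qv_\kappa+\Gamma_\kappa+r^\kappa$ satisfies $-i\Lambda p=\partial_tv_\kappa\in L^2$. Hence $\langle p,\partial_tv_\kappa\rangle=0$. This is (2.9) for the pair $(v_\kappa,\Gamma_\kappa+r^\kappa)$, and we pass to the limit. ∎

From now on $Q=1+F'(u)$, the Hessian of $H$.

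**Lemma 2.3.** *Let $u$ be a solution with $\|u\|_{X_1}$ small. Set*
$$\Gamma=F''(u)(\dot u,\dot u),\qquad e=H(u)+\tfrac12\langle Q\ddot u,\ddot u\rangle+\langle\Gamma,\ddot u\rangle .$$
*Then $\partial_t\ddot u=-i\Lambda(Q\ddot u+\Gamma)$, and*
$$e\sim\|u\|_{H^3}^2,\qquad\|\dot u\|_{H^{3/2}}+\|\ddot u\|_Y\lesssim\|u\|_{H^3},\tag{2.10}$$
$$\dot e=\tfrac52\langle F''(u)(\dot u,\ddot u),\ddot u\rangle+\langle F'''(u)(\dot u,\dot u,\dot u),\ddot u\rangle.\tag{2.11}$$

*Proof.* Let $c=\|u\|_{X_1}$. By (1.3) and (2.7), $\dot u$ is continuous with values in $X$, and $\|\dot u\|_X\lesssim c$. The same estimates give $\|\dot u\|_{H^{3/2}}\lesssim\|u\|_{H^3}$ and
$$\|F(u)\|_{H^3}+\|F'(u)\dot u\|_{H^{3/2}}+\|\Gamma\|_2\lesssim c\|u\|_{H^3}.$$
Since
$$\ddot u=-i\Lambda Q\dot u=-\Lambda^2u-\Lambda^2F(u)-i\Lambda F'(u)\dot u,$$
we obtain (2.10). By (2.6), $Q$ is $C^1$ and $\Gamma$ is Lipschitz, with
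$$\dot Q=F''(u)(\dot u,\cdot),\qquad\dot\Gamma=2F''(u)(\dot u,\ddot u)+F'''(u)(\dot u,\dot u,\dot u).$$
As $H(u)$ is conserved, (2.11) follows from (2.9). ∎

# Chapter 3. Normal form and energy estimates

## 3.1. Trilinear forms

Up to a normalizing constant,
$$H_3(u_1,u_2,u_3)=\sum_{\iota\in\{\pm\}^3}\int_{\xi_1+\xi_2+\xi_3=0}m_\iota(\xi)\prod_j\widehat{u_j^{\iota_j}}(\xi_j).$$
The lines $\xi_j=0$ divide the plane of integration into six sectors. In each sector two frequencies have the same sign. Call their absolute values $a$ and $b$, so that the third has absolute value $a+b$. By (2.4), on each sector $m_\iota$ is a constant multiple of $\sqrt\theta$, where
$$\theta=\frac{ab}{(a+b)^2}.$$

Let $\Phi_\iota=\sum_j\iota_j|\xi_j|^{3/2}$. For $t\geq1$, we define real symmetric forms $B$, $B_t$, $H_t^\flat$ by the respective symbols
$$\frac{im_\iota}{\Phi_\iota},\qquad\frac{im_\iota}{\Phi_\iota}\big(1-\chi(t\theta)\big),\qquad m_\iota\,\chi(t\theta).$$
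By construction,
$$
\begin{aligned}
\frac d{dt}B_t(u_1,u_2,u_3)={}&(H_3-H^\flat_t+\partial_tB_t)(u_1,u_2,u_3)\\
&+B_t(\mathcal Lu_1,u_2,u_3)+B_t(u_1,\mathcal Lu_2,u_3)+B_t(u_1,u_2,\mathcal Lu_3).
\end{aligned}\tag{3.1}
$$
Similarly, the symmetric bilinear operator defined by $\langle N(f,g),v\rangle=B(f,g,v)$ satisfies
$$\mathcal LN(f,g)=F_2(f,g)+N(\mathcal Lf,g)+N(f,\mathcal Lg).\tag{3.2}$$

Consider three functions localized at dyadic frequencies. We denote the largest frequency by $\lambda$ and the smallest by $\mu$. The forms vanish unless the two largest are comparable. We say that a form $T$ has *size* $\mathsf s$ if, for such functions,
$$|T(f_1,f_2,f_3)|\lesssim\mathsf s\prod_j\|f_j\|_{p_j}\quad\text{whenever }1\le p_j\le\infty,\ \ \sum_j1/p_j=1.$$

**Lemma 3.1.** *The forms $H_3$ and $H_t^\flat$ have size $(\mu/\lambda)^{1/2}$. The forms $B$, $B_t$ and $t\partial_tB_t$ have size $\lambda^{-1}\mu^{-1/2}$. Moreover $H^\flat_t$ vanishes unless $\lambda\gtrsim t\mu$, while $B_t$ and $\partial_tB_t$ vanish unless $\lambda\lesssim t\mu$.*

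*Proof.* Write
$$\Phi_0=(a+b)^{3/2}-a^{3/2}-b^{3/2}=\frac34ab\int_0^1\!\!\int_0^1(as+bs')^{-1/2}\,ds\,ds'.$$
Each $|\Phi_\iota|$ is the sum of $\Phi_0$ and possibly of $2a^{3/2}$ and $2b^{3/2}$. Therefore $|\Phi_\iota|\gtrsim\lambda^{1/2}\mu$ and $|(a\partial_a)^j(b\partial_b)^l\Phi_\iota|\lesssim|\Phi_\iota|$. The function $\theta\sim\mu/\lambda$ has the same property.

After dyadic localization in $a$ and $b$, each symbol is thus the Fourier transform of a kernel whose $L^1$ norm is bounded by the stated size. We conclude by Hölder's inequality. ∎

**Lemma 3.2.** *For $p\in\{2,\infty\}$,*
$$\|F_2(f,g)\|_2\lesssim\|f\|_W\|g\|_2,\qquad\|F_2(f,g)\|_{H^{1/2}}\lesssim\|f\|_{\mathcal D}\|g\|_2,\tag{3.3}$$
$$\sum_\lambda\langle\lambda\rangle^{1/2}\|P_\lambda F_2(f,g)\|_\infty\lesssim\|f\|_{\mathcal D}\|g\|_W,\qquad|\Lambda F_2(f,g)|_p\lesssim\|f\|_{\mathcal D}\sum_\lambda\lambda^{1/2}\|g_\lambda\|_p,\tag{3.4}$$
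$$\|P_{\lambda_0}\Lambda N(f_{\lambda_1},g_{\lambda_2})\|_p\lesssim\lambda_0(\lambda_1\lambda_2)^{-1/2}\|f_{\lambda_1}\|_\infty\|g_{\lambda_2}\|_p,\tag{3.5}$$
$$\|P_\lambda\Lambda N(f,g)\|_2\lesssim\min(\lambda,\lambda^{1/2})\|f\|_{\mathcal D}\|g\|_Y,\tag{3.6}$$
$$\|P_\lambda\Lambda N(f,\Lambda g)\|_2\lesssim\lambda\|f\|_{\mathcal D}\|g\|_2\quad\text{if }\lambda\le1.\tag{3.7}$$

*Proof.* Let $\lambda_1,\lambda_2,\lambda_0$ be the frequencies of $f$, of $g$ and of the output.

Fix $\lambda_1$. The interactions with $\lambda_2\gg\lambda_1$ have $\lambda_0\sim\lambda_2$ and size $(\lambda_1/\lambda_2)^{1/2}$. The others have $\lambda_0\lesssim\lambda_1$, and the sum of their sizes is bounded. Hence $F_2(f_{\lambda_1},\cdot)$ has norm $O(\|f_{\lambda_1}\|_\infty)$ on $L^2$, and norm $O(\langle\lambda_1\rangle^{1/2}\|f_{\lambda_1}\|_\infty)$ from $L^2$ to $H^{1/2}$. This proves (3.3).

For (3.4), fix $\lambda_1,\lambda_2$ and sum over the possible outputs:
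$$\sum_{\lambda_0}\langle\lambda_0\rangle^{1/2}(\mu/\lambda)^{1/2}\lesssim\langle\lambda_1\rangle^{1/2},\qquad\sum_{\lambda_0}\lambda_0(\mu/\lambda)^{1/2}\lesssim(\lambda_1\lambda_2)^{1/2}.$$

Inequality (3.5) holds because $\lambda^2\mu\sim\lambda_0\lambda_1\lambda_2$. Summing it over $\max(\lambda_1,\lambda_2)\gtrsim\lambda_0$ gives (3.6). If $\lambda_0\le1$, then $\lambda_2\lesssim\langle\lambda_1\rangle$, which gives (3.7). ∎

## 3.2. Quadratic and cubic terms in the equation

In the rest of Chapters 3 and 4, Assumption 1.2 is in force. We write $F$ and $G$ for $F(u)$ and $G(u)$.

**Lemma 3.3.** *One has*
$$\|u\|_{X_1}+\|\dot u\|_X\lesssim\varepsilon_1t^{-2/5},\quad\|F\|_{X_1}\lesssim\varepsilon_1^2t^{-4/5},\quad\|G\|_{X_1}+\|G'(u)\dot u\|_X\lesssim\varepsilon_1^3t^{-6/5},\tag{3.8}$$
$$\|\dot u_\lambda\|_\infty\lesssim\varepsilon_1t^{-1/2}\min(\lambda^{3/2},\lambda^{-1/5}),\qquad|\Lambda F|_\infty\lesssim\varepsilon_1^2t^{-1},\tag{3.9}$$
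$$\|G'(u)v\|_2+\|G''(u)(\dot u,v)\|_2+\|F'''(u)(\dot u,\dot u,v)\|_2\lesssim\varepsilon_1^2t^{-1}\|v\|_2,\tag{3.10}$$
$$\|F\|_{H^2}\lesssim\varepsilon_1t^{-1/2}\|u\|_{H^2},\qquad\|G\|_{H^2}\lesssim\varepsilon_1^2t^{-1}\|u\|_{H^2}.\tag{3.11}$$

*Proof.* The inequality $\|f\|_{12}\le\|f\|_\infty^{5/6}\|f\|_2^{1/6}$ and (1.6) give $\|u\|_{12}\lesssim\varepsilon_1t^{-2/5}$ and $\|u_\lambda\|_{12}\lesssim\varepsilon_1t^{-2/5}\lambda^{-23/12}$ for $\lambda\ge1$. This bounds $u$ in $X_1$. The rest of (3.8) follows from (2.7).

The first part of (3.9) follows from $\dot u=-i\Lambda(u+F)$ and $X_1\subset C^{17/10}$. The second follows from (3.4) and $|\Lambda G|_\infty\lesssim\|G\|_{X_1}$.

In particular $\|\dot u\|_W\lesssim\varepsilon_1t^{-1/2}$. In (3.10) we apply (2.8) to the contribution of $F_3$. The other contributions contain three factors in $X$, and we apply (2.6).

For (3.11), we use Leibniz' rule together with (3.3) and (2.8) for $F_2$ and $F_3$, placing the factor with the most derivatives in $L^2$. For the higher terms we use (2.7). ∎

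## 3.3. The truncated normal form

The following proposition is the key step.

**Proposition 3.4.** *Let $v\in L^\infty([1,T];Y)$ solve $\mathcal Lv=-i\Lambda(g_1+g_2)$. Assume that, for a bounded function $\mathcal N(t)$,*
$$\|v\|_Y\lesssim\mathcal N,\qquad\|g_1\|_{H^{1/2}}\lesssim\varepsilon_1t^{-1/2}\mathcal N,\qquad\|g_2\|_2\lesssim\varepsilon_1^2t^{-1}\mathcal N.$$
*Then*
$$|B_t(\dot u,v,v)|\lesssim\varepsilon_1t^{-1/2}\mathcal N^2,\qquad\Big|\frac d{dt}B_t(\dot u,v,v)-H_3(\dot u,v,v)\Big|\lesssim\varepsilon_1t^{-1}\mathcal N^2.$$

*Proof.* We estimate the terms of (3.1). That identity holds for each triple of dyadic pieces. The sums below converge absolutely, so it holds in the sense of distributions for $(\dot u,v,v)$.

**Step 1: The part which is not removed.** On the support of $H_t^\flat$ one has $\mu/\lambda\lesssim1/t$. If $\dot u$ has the smallest frequency, we apply the Cauchy–Schwarz inequality to the two factors $v$. Otherwise we use $\sum_{\mu\lesssim\lambda/t}(\mu/\lambda)^{1/2}\lesssim t^{-1/2}$. In both cases,
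$$|H^\flat_t(\dot u,v,v)|\lesssim t^{-1/2}\sum_\nu\|\dot u_\nu\|_\infty\|v\|_2^2\lesssim\varepsilon_1t^{-1}\mathcal N^2.$$

**Step 2: The first argument.** Making the same distinction, we obtain from Lemma 3.1
$$|B_t(\Lambda f,v,v)|\lesssim\|f\|_\infty\|v\|_2^2+\|v\|_2\sum_{\mu\le\lambda\lesssim t\mu}(\lambda/\mu)^{1/2}\|f_\lambda\|_\infty\|v_\mu\|_2.$$
In this sum, $(\lambda/\mu)^{1/2}\lesssim t^{1/5}(\lambda/\mu)^{3/10}$. Since $3/10<19/60$, we deduce
$$|B_t(\Lambda f,v,v)|\lesssim\min\Big(\|f\|_\infty+\sum_\lambda\lambda^{1/2}\|f_\lambda\|_\infty,\ t^{1/5}\|f\|_X\Big)\|v\|_Y^2.\tag{3.12}$$
The same inequality holds for $t\partial_tB_t$.

The first bound, with $f=-i(u+F)$, shows that $B_t(\dot u,v,v)$ and $t(\partial_tB_t)(\dot u,v,v)$ are $O(\varepsilon_1t^{-1/2}\mathcal N^2)$. Next,
$$\mathcal L\dot u=-i\Lambda\big(2F_2(u,\dot u)+G'(u)\dot u\big).$$
For the quadratic term we use the first bound in (3.12) and (3.4). For the other term we use the second bound and (3.8). This gives $|B_t(\mathcal L\dot u,v,v)|\lesssim\varepsilon_1^2t^{-1}\mathcal N^2$.

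**Step 3: The other arguments.** We claim that
$$|B_t(\dot u,\Lambda g,v)|\lesssim\varepsilon_1t^{-1/2}\min\big(\|g\|_{H^{1/2}},\,t^{1/2}\|g\|_2\big)\|v\|_Y.\tag{3.13}$$
We identify comparable frequencies in the notation. According as the smallest frequency is that of $g$, of $\dot u$ or of $v$, the summand is bounded by
$$\frac\mu\lambda\|\dot u_\lambda\|_\infty\|g_\mu\|_2\|v_\lambda\|_2,\qquad\Big(\frac\lambda\mu\Big)^{1/2}\|\dot u_\mu\|_\infty\|g_\lambda\|_2\|v_\lambda\|_2,\qquad\Big(\frac\lambda\mu\Big)^{1/2}\|\dot u_\lambda\|_\infty\|g_\lambda\|_2\|v_\mu\|_2.$$
The first sum is $O(\|\dot u\|_W\|g\|_2\|v\|_2)$. The other two are bounded respectively by
$$|\dot u|_\infty\|g\|_{H^{1/2}}\|v\|_2\qquad\text{and}\qquad\|\dot u\|_W\|g\|_{H^{1/2}}|v|_2.$$
Since $\lambda\lesssim t\mu$, they are also $O(t^{1/2}\|\dot u\|_W\|g\|_2\|v\|_2)$. With (3.9), this proves (3.13).

Applying the two bounds in (3.13) to $g_1$ and $g_2$ respectively, we find $|B_t(\dot u,\mathcal Lv,v)|\lesssim\varepsilon_1^2t^{-1}\mathcal N^2$. ∎

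## 3.4. Equation for the new unknown

Set $w=u+i\Lambda N(u,u)$. The operator $\Lambda N$ commutes with dilations, and $x\partial_xu=Zu-\frac32t\dot u$ belongs to $Y$. Hence
$$Zw=Zu+2i\Lambda N(u,Zu).$$
By (3.2),
$$\mathcal Lw=-i\Lambda\big[G+2N(u,i\Lambda F)\big].\tag{3.14}$$

**Proposition 3.5.** *One has*
$$\|P_\lambda\mathcal Lw\|_2\lesssim\min(\lambda,1)\,\varepsilon_1^2t^{-1}\big(\|u\|_{H^3}+\|u\|_Y\big),\tag{3.15}$$
$$\|P_\lambda\mathcal LZw\|_2\lesssim\lambda\,\varepsilon_1^2t^{-1}\|Zu\|_Y\quad\text{if }\lambda\le1.\tag{3.16}$$

*Proof.* The term $\Lambda G$ is covered by (3.11). In the other term of (3.14), we use (3.5) with the input of higher frequency in $L^2$. This gives the bound
$$\lambda|u|_\infty\sum_{\nu\gtrsim\lambda}\nu\|P_\nu F\|_2+\lambda|\Lambda F|_\infty\sum_{\nu\gtrsim\lambda}\nu^{-1/2}\|u_\nu\|_2 .$$
Then (3.15) follows from (3.9) and (3.11).

With $v=Zu$, (1.5) and (3.2) give
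$$\mathcal LZw=-i\Lambda\big[G'(u)v+2N(i\Lambda F,v)+2N(u,i\Lambda F'(u)v)\big].$$
We bound the first term by (3.10), and the second by (3.5) and (3.9). For the third we use (3.7) and $\|F'(u)v\|_2\lesssim\varepsilon_1t^{-1/2}\|v\|_2$, which follows from (3.3) and (3.10). ∎

## 3.5. Energy estimates

*Proof of Theorem 1.3.* Proposition 3.4 applies to $v=Zu$, with $\mathcal N=\|Zu\|_Y$ and
$$g_1=2F_2(u,v),\qquad g_2=G'(u)v.$$
It also applies to $v=\ddot u$, with $\mathcal N=\|u\|_{H^3}$ and
$$g_1=2F_2(u,v)+2F_2(\dot u,\dot u),\qquad g_2=G'(u)v+G''(u)(\dot u,\dot u).$$
The hypotheses follow from (2.10), (3.3) and (3.10). Here we use Leibniz' rule to write $\|F_2(\dot u,\dot u)\|_{H^1}\lesssim\|\dot u\|_W\|\dot u\|_{H^1}$.

Since $F''(u)=2F_2+G''(u)$, Lemmas 2.2 and 2.3 and estimate (3.10) give
$$\dot e=5H_3(\dot u,\ddot u,\ddot u)+O\big(\varepsilon_1^2t^{-1}\|u\|_{H^3}^2\big),$$
$$\frac d{dt}\frac12\langle QZu,Zu\rangle=H_3(\dot u,Zu,Zu)+O\big(\varepsilon_1^2t^{-1}\|Zu\|_2^2\big).$$
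Let $S=|D|^{-9/10}\chi(D)$, and define
$$\mathcal E=e-5B_t(\dot u,\ddot u,\ddot u)+\frac12\langle QZu,Zu\rangle-B_t(\dot u,Zu,Zu)+\|Sw\|_2^2+\|SZw\|_2^2.$$
By (2.10), (3.6) and Proposition 3.4,
$$\mathcal E\sim\|u\|_{H^3}^2+\|u\|_Y^2+\|Zu\|_Y^2.$$
Propositions 3.4 and 3.5, and the convergence of $\sum_{\lambda\le1}\lambda^{1/10}$, give
$$|\dot{\mathcal E}|\lesssim\varepsilon_1t^{-1}\mathcal E .$$

Thus $\mathcal E$ agrees almost everywhere with a Lipschitz function. It is $O(\varepsilon^2)$ near $t=1$ by Proposition 1.1. Gronwall's lemma yields (1.7) for almost every $t$. Since $u$ and $Zu$ are continuous with values in distributions, (1.7) holds for every $t$. ∎

# Chapter 4. $L^\infty$ estimates and asymptotic behavior

## 4.1. Consequences of the Sobolev estimates

By (3.5),
$$\|P_\lambda(w-u)\|_p\lesssim\lambda|u|_\infty\sum_{\nu\gtrsim\lambda}\nu^{-1/2}\|u_\nu\|_p.$$
Using (1.6), (1.7) and $\varepsilon_1^2\le\varepsilon$, we get
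$$\|P_\lambda(w-u)\|_2\lesssim\varepsilon t^{\delta-1/2}\min(\lambda,\lambda^{-5/2}),\qquad\|P_\lambda(w-u)\|_\infty\lesssim\varepsilon t^{-1}\langle\lambda\rangle^{1/2}\omega(\lambda).\tag{4.1}$$

Introduce the profile $U=e^{it\Lambda}w$. The field $Z$ commutes with $e^{it\Lambda}$, so
$$x\partial_xU=e^{it\Lambda}\big(Zw-\tfrac32t\mathcal Lw\big).$$
It follows from (1.7), (3.6), (3.15) and (4.1) that
$$
\begin{aligned}
\|U_\lambda\|_2&\lesssim\varepsilon t^\delta\langle\lambda/t\rangle^{1/2}\min(\lambda^{9/10},\lambda^{-3}),\\
\lambda\|xU_\lambda\|_2&\lesssim\varepsilon t^\delta\langle\lambda/t\rangle^{1/2}\min(\lambda^{9/10},1).
\end{aligned}
$$
Set $I_r=\{r^{-1}\le|\xi|\le r\}$ for $r\ge2$. We deduce first that
$$\|\widehat U(t)\|_{H^1(I_r)}\lesssim\varepsilon\,r\,t^\delta.\tag{4.2}$$
Next, the inequality $\|f\|_1^2\lesssim\|f\|_2\|xf\|_2$ gives
$$\lambda^{1/4}\|U_\lambda\|_1\lesssim\varepsilon t^\delta\ell(\lambda)^{-1/20}\omega(\lambda)\qquad(\lambda\lesssim t).\tag{4.3}$$
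By van der Corput's lemma, the left hand side of (4.3) also controls $t^{1/2}\|w_\lambda\|_\infty$.

## 4.2. The asymptotic equation

Define
$$\Theta(t,\xi)=\gamma\xi^2\int_1^t|\widehat U(s,\xi)|^2\frac{ds}s,\qquad V=e^{i\Theta}\widehat U.$$

**Proposition 4.1.** *Let $\sigma>0$ be a small enough fixed number, and assume $\delta\le\sigma/20$. If $1\le\tau\le t_1\le t_2\le\min(2\tau,T)$ and $\ell(|\xi|)\le\tau^\sigma$, then*
$$|V(t_2,\xi)-V(t_1,\xi)|\lesssim\varepsilon\tau^{-3\sigma}.$$

*Proof.* Set $r=2\tau^\sigma$ and $R=r^{100}$. Below, $t\in[t_1,t_2]$, so that $t^\delta\lesssim r$, and the exponents $C$ are absolute constants. We take $\sigma$ so small that each quantity $R^C\tau^{-1/16}$ which occurs is $O(r^{-37})$. We call a term *negligible* if its Fourier transform is $O(\varepsilon\tau^{-1}r^{-37})$ in $L^2(I_r)$.

Let $\Pi(\xi)=\chi(\xi/R)-\chi(2R\xi)$, $w'=\Pi(D)w$ and $a=\Pi\widehat U$. By (4.2) and (3.15),
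$$\|a\|_{H^1}+\tau\|\partial_ta\|_2\lesssim\varepsilon R^2.\tag{4.4}$$

**Step 1: Reduction to a localized cubic term.** The cubic part of (3.14) is $-i\Lambda\mathcal C(u,u,u)$, where
$$\mathcal C(u_1,u_2,u_3)=F_3(u_1,u_2,u_3)+2N\big(u_1,i\Lambda F_2(u_2,u_3)\big).$$
The remaining part is $-i\Lambda[G-F_3(u,u,u)+2N(u,i\Lambda G)]$. By (2.6), (3.5) and (3.8), it is $O(\varepsilon r^2\tau^{\delta-6/5})$ in $L^2$ at frequencies in $I_r$. It is therefore negligible.

Put $\|f\|_*=\sum\ell(\lambda)^{1/2}\|f_\lambda\|_2$. By (2.8), (3.4) and (3.5), for each $j$,
$$\|P_\lambda\Lambda\mathcal C(u_1,u_2,u_3)\|_2\lesssim(\lambda+\lambda^{3/2})\|u_j\|_*\prod_{i\ne j}\|u_i\|_{\mathcal D}.$$
Since $R\lesssim\tau$, estimates (1.6), (1.7) and (4.1) give
$$\|w'\|_{\mathcal D}\lesssim\tau^{-1/2},\qquad\|u-w'\|_*\lesssim\varepsilon\tau^\delta(R^{-2/5}+\tau^{-1/2}).$$
Hence $\mathcal Lw=-i\Pi(D)\Lambda\mathcal C(w',w',w')$, up to negligible terms.

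**Step 2: The kernel.** Let $c_\iota(\xi_1,\xi_2,\xi_3)$ be the symbols of $\mathcal C$. They are real, even and homogeneous of degree zero. Choose a cut-off $\widetilde\Pi$ of the same form as $\Pi$, equal to one on its support. Then
$$\Pi(D)\Lambda\mathcal C(w',w',w')(x)=\sum_\iota\int_{\mathbb R^3}\mathsf K_\iota(y)\prod_jw'^{\,\iota_j}(x-y_j)\,dy,$$
where, with $\xi_0=\xi_1+\xi_2+\xi_3$,
$$\widehat{\mathsf K}_\iota=\Pi(\xi_0)|\xi_0|^{3/2}c_\iota\prod_{j=1}^3\widetilde\Pi(\xi_j).$$
We claim that
$$\int|\mathsf K_\iota(y)|\langle y\rangle^{1/4}dy\lesssim R^C.\tag{4.5}$$

On the support of the cut-offs, each term of $c_\iota$ is smooth except on at most one plane $\zeta=\xi_i+\xi_j=0$. There are two cases.

- In $F_3$, the singularity comes from $\mathbb P_1(\zeta)$ in (2.5). By (2.1), $|k|\lesssim|\zeta|$ and $|\partial_\zeta k|\lesssim1$. This kernel is tested against two vectors $E(\xi)$, which are $O(R^C)$ in $L^1_z$, as are their derivatives.
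- In $N(\cdot,i\Lambda F_2)$, the symbol bounds in the proof of Lemma 3.1 show that the term is $O(R^C|\zeta|^{3/2})$. Its $\zeta$ derivative is $O(R^C|\zeta|^{1/2})$. The same bounds hold after tangential differentiation.

Take as coordinates $\zeta$, $\xi_i$ and the third frequency. Each term is continuous across $\zeta=0$, and its derivatives of order at most one in each coordinate are $O(R^C)$. By Plancherel's theorem, its kernel multiplied by $\prod\langle y_j\rangle$, in the dual coordinates, is $O(R^C)$ in $L^2$. The Cauchy–Schwarz inequality gives (4.5). In particular, $c_\iota$ extends continuously across these planes.

**Step 3: Stationary phase.** Let
$$\mathsf w=e^{-i\pi/4}t^{-1/2}\beta(\xi_*)e^{i\Psi}a(t,\xi_*).$$
Apply Lemma A.1 to the amplitude $e^{-iy\xi}a(t,\xi)$. With (4.4), this gives
$$\|w'\|_\infty+\|\mathsf w\|_\infty\lesssim\varepsilon R^Ct^{-1/2},\qquad\|w'(\cdot-y)-e^{-iy\xi_*}\mathsf w\|_2\lesssim\varepsilon R^C\min(1,t^{-1/4}\langle y\rangle).$$
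The minimum is at most $t^{-1/16}\langle y\rangle^{1/4}$. By (4.5),
$$\Pi(D)\Lambda\mathcal C(w',w',w')=\sum_\iota\widehat{\mathsf K}_\iota(\iota_1\xi_*,\iota_2\xi_*,\iota_3\xi_*)\prod_j\mathsf w^{\iota_j}+O_{L^2}(\varepsilon R^Ct^{-17/16}).$$

We group the terms according to $k=\iota_1+\iota_2+\iota_3\in\{\pm1,\pm3\}$, and set $a_k=a^{(3+k)/2}\bar a^{(3-k)/2}$. Since $|\xi|^{3/2}\beta(\xi)^2=\frac2{3\pi}\xi^2$, the group of index $k$ is a constant multiple of
$$t^{-3/2}\beta(\xi_*)e^{ik\Psi}\,\xi_*^2\,\Pi(k\xi_*)\,a_k(t,\xi_*).$$
We now use Lemma A.1 in the reverse direction, with amplitude $\xi^2\Pi(k\xi)a_k$, and take Fourier transforms. On $I_r$ we obtain
$$\partial_t\widehat U=-\frac{i\xi^2}t\sum_k\gamma_k\,e^{it\nu_k|\xi|^{3/2}}a_k(t,\xi/k)+O_{L^2}(\varepsilon\tau^{-1}r^{-37}),\tag{4.6}$$
where $\nu_k=1-k|k|^{-3/2}$ and the $\gamma_k$ are bounded constants. For $k=1$,
$$\gamma_1=\frac2{3\pi}\sum_{\iota_1+\iota_2+\iota_3=1}c_\iota(\iota_1,\iota_2,\iota_3)=\gamma$$
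by Lemma A.2.

**Step 4: Integration in time.** On $I_r$ one has $a_1=|\widehat U|^2\widehat U$. Thus the term $k=1$ of (4.6) disappears from $\partial_tV$.

For $k\ne1$ one has $\nu_k\ne0$, and we integrate by parts in time. By (4.4), and since $\|\partial_t\Theta\|_{L^\infty(I_r)}\lesssim R^C/\tau$, these terms contribute $O(\varepsilon R^C/\tau)$ in $L^2(I_r)$. Therefore
$$\|V(t_2)-V(t_1)\|_{L^2(I_r)}\lesssim\varepsilon r^{-37}.$$
On the other hand, (4.2) gives $\|\Theta\|_{H^1(I_r)}\lesssim r^7$ and $\|V\|_{H^1(I_r)}\lesssim\varepsilon r^9$. The inequality $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{H^1}$ on $I_r$ completes the proof. ∎

## 4.3. End of the proofs

*Proof of Theorem 1.4.* Fix $\sigma$ small, and take $\varepsilon_1$ so small that $\delta\le\sigma/20$. We claim that
$$|\xi|^{1/4}|\widehat U(t,\xi)|\lesssim\varepsilon\,\omega(|\xi|)\qquad(|\xi|\le2t).\tag{4.7}$$
Let $\tau_\xi=\ell(|\xi|)^{1/\sigma}$. For $t\le\tau_\xi$, the claim follows from (4.3). For $t>\tau_\xi$, we sum Proposition 4.1 over the intervals $[2^j\tau_\xi,2^{j+1}\tau_\xi]$. Since $|V|=|\widehat U|$,
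$$|\widehat U(t,\xi)|\le|\widehat U(\tau_\xi,\xi)|+C\varepsilon\,\ell(|\xi|)^{-3},$$
and (4.7) follows.

It remains to bound $\|u_\lambda\|_\infty$. If $\lambda>t$, Bernstein's inequality and (1.7) give
$$\|u_\lambda\|_\infty\lesssim\varepsilon t^\delta\lambda^{-5/2}\lesssim\varepsilon t^{-1/2}\omega(\lambda).$$
If $\lambda\le t$, estimate (4.1) allows us to replace $u$ by $w$. When $\ell(\lambda)\ge t^\sigma$, we use (4.3). When $\ell(\lambda)\le t^\sigma$, Lemma A.1, (4.2) and (4.7) give
$$\|w_\lambda\|_\infty\lesssim\varepsilon t^{-1/2}\omega(\lambda)+\varepsilon\ell(\lambda)^Ct^{\delta-3/4}\lesssim\varepsilon t^{-1/2}\omega(\lambda),$$
provided $\sigma$ was chosen small enough. ∎

*End of the proof of Theorem 1.5.* By Proposition 4.1, $V(t)$ converges to a continuous function $V_\infty$ at the rate $t^{-3\sigma}$, uniformly on compact subsets of $\mathbb R\setminus\{0\}$. Hence $\Theta-\gamma\xi^2|V_\infty|^2\log t$ converges locally uniformly. There is thus a function $\alpha$, with $|\alpha|=|V_\infty|$, such that
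$$e^{i\gamma\xi^2|\alpha|^2\log t}\,\widehat U(t)\longrightarrow\alpha$$
locally uniformly outside the origin. It inherits the bound (4.7), and so extends continuously by $\alpha(0)=0$.

Lemma A.1, (4.1) and (4.2) now give (1.9) for each dyadic piece. The pieces can be summed by (1.8), because $\sum\omega(\lambda)<\infty$.

For (1.10), we use (4.7) and dominated convergence on $|\xi|\le t$. The frequencies $|\xi|>t$ and the difference $w-u$ tend to zero in $L^2$, by (1.7) and (4.1). Finally, (2.6) and (3.8) give $H(u_0)=H(u(t))=\frac12\|u(t)\|_2^2+o(1)$. This determines $\|\alpha\|_2$. ∎

# Appendices

## A.1. Stationary phase

**Lemma A.1.** *Let $a\in H^1(\mathbb R)$ be supported in $I_R$, let $t\ge1$ and let $k\in\{\pm1,\pm3\}$. Then*
$$\frac1{2\pi}\int e^{ik(x\xi-t|\xi|^{3/2})}a(\xi)\,d\xi=\frac{e^{-\frac{i\pi}4\operatorname{sgn}k}}{\sqrt{|k|t}}\beta(\xi_*)e^{ik\Psi}a(\xi_*)+\mathsf r(x),$$
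*where $t^{3/4}\|\mathsf r\|_\infty+t^{1/4}\|\mathsf r\|_2\lesssim R^C\|a\|_{H^1}$.*

*Proof.* The only critical point of the phase is $\xi_*$. If $\xi_*\notin I_{2R}$, the derivative of the phase is at least $cR^{-C}(t+|x|)$ in modulus on $I_R$. One integration by parts gives $|\mathsf r|\lesssim R^C(t+|x|)^{-1}\|a\|_{H^1}$.

If $\xi_*\in I_{2R}$, write
$$a=a(\xi_*)\chi\big(4(\xi/\xi_*-1)\big)+\tilde a.$$
The usual stationary phase formula applies to the first term. The second satisfies $|\tilde a(\xi)|\lesssim R^C|\xi-\xi_*|^{1/2}\|a\|_{H^1}$. We use this bound directly where $|\xi-\xi_*|\le t^{-1/2}$. Elsewhere we integrate by parts once, the derivative of the phase being at least $cR^{-1/2}t|\xi-\xi_*|$ in modulus. Both contributions are $O(R^Ct^{-3/4}\|a\|_{H^1})$.

In this second case $|x|\lesssim R^{1/2}t$, so the $L^2$ bound follows as well. ∎

## A.2. The resonant coefficient

The following number is the Stokes frequency shift of the interfacial wave. Formal expansions of this kind are classical; see Nayfeh and Saric [NS].

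**Lemma A.2.** *One has*
$$\sum_{\iota_1+\iota_2+\iota_3=1}c_\iota(\iota_1,\iota_2,\iota_3)=\frac{1-2A^2}{16}.$$

*Proof.* The sum is the coefficient of $e^{ix}$ in $\mathcal C(u,u,u)$ for $u=e^{ix}$, that is, for $\eta=\cos x$ and $\psi=\sin x$. Symbols are evaluated at $\zeta=0$ by continuity. Thus $\mathbb P(0)=M_2$, and the zero mode does not contribute to $N(u,i\Lambda F_2)$. Replace integrals in $x$ by mean values. Since the coefficient is real, it equals
$$H_4(u,u,u,u)+2\big\langle N(u,u),i\Lambda F_2(u,u)\big\rangle .$$

The first two terms of (2.5) are $-3/64$ and $3/32$. The two components of $hM_1Eq$ are $Ab$ and $\sqrt{1-A^2}\,b$, where
$$b=\tfrac12e^z(1-\cos2x,\ \sin2x).$$
The function $p=\frac12(e^{2z}-e^z)\sin2x$ satisfies $\Delta p=\operatorname{div}b$. On $z=0$, it satisfies both $p=0$ and $\partial_zp=b_2$. Thus $\nabla p$ is the projection of $b$ for both boundary conditions. Its squared norm is $1/16$, so
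$$H_4(u,u,u,u)=4\Big(-\frac3{64}+\frac3{32}-\frac1{32}\Big)=\frac1{16}.$$

Next, (2.4) gives
$$F_2(u,u)=\frac A2|D|^{-1}\big((\partial_x\psi)^2-(|D|\psi)^2\big)-iA|D|^{-1/2}\big(\partial_x(\eta\partial_x\psi)+|D|(\eta|D|\psi)\big)=\frac A4\cos2x.$$
Applying (3.2) to the free wave $e^{i(x-t)}$, we find that the second harmonics of $N(u,u)$ are
$$\frac A{8i}\sum_\pm\frac{e^{\pm2ix}}{2^{3/2}\mp2}.$$
Therefore
$$2\big\langle N(u,u),i\Lambda F_2(u,u)\big\rangle=-\frac{A^2}{32}\sum_\pm\frac{2^{3/2}}{2^{3/2}\mp2}=-\frac{A^2}8.\qquad∎$$

## A.3. Local existence results

*Proof of Proposition 1.1.* We use only the results of Chapter 2.

**Step 1: Approximate solutions.** Let $\Pi_n=\mathbf 1_{|D|\le n}$. By the theorem of M. Riesz, these projections are uniformly bounded on $X$ and $X_1$. We solve in $\Pi_nL^2$ the ordinary differential equation
$$\partial_tu^n=-i\Lambda\Pi_n\big(u^n+F(u^n)\big),\qquad u^n(t_0)=\Pi_nu_0.$$
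The operator $i\Lambda\Pi_n$ is skew-adjoint, so the proof of Lemma 2.3 gives (2.10) and (2.11) uniformly in $n$. As long as $\|u^n\|_{X_1}\le3c_0$, (2.6) implies $|\dot e|\lesssim e$. Moreover, by interpolation,
$$\|u^n(t)-u^n(t_0)\|_{X_1}\lesssim\|u^n(t)-u^n(t_0)\|_{H^{5/2}}\lesssim|t-t_0|^{1/3}\sup\|u^n\|_{H^3}.$$
For large $n$, one has $\|\Pi_nu_0\|_{X_1}\le2c_0$. We thus get the bounds of *i)* for $u^n$, on an interval depending only on $\|u_0\|_{H^3}$.

**Step 2: Estimates for the differences.** For $m>n$, set $d=u^m-u^n$ and $\widetilde Q=1+\int_0^1F'(u^n+sd)\,ds$. Then
$$\partial_td=-i\Lambda\Pi_m\widetilde Qd-i\Lambda(\Pi_m-\Pi_n)F(u^n).$$
The last term is $O(n^{-3/2})$ in $L^2$, by (2.7). The operator $\widetilde Q$ is symmetric and close to the identity, and its time derivative is bounded on $L^2$. Applying Gronwall's lemma to $\langle\widetilde Qd,d\rangle$, we see that $(u^n)$ converges in $C^0L^2$, hence in $C^0H^{5/2}$. The limit is a solution.

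The same computation, without projections, shows that two solutions which are small in $X_1$ satisfy
$$\|u(t)-u'(t)\|_2\le Ce^{C|t-t_0|}\|u(t_0)-u'(t_0)\|_2.\tag{A.1}$$
Since solutions are continuous in $X_1$, this proves uniqueness.

**Step 3: The vector field.** For $\kappa>1$ close to one, $u^\kappa(t,x)=u(\kappa^{3/2}t,\kappa x)$ is a solution. The quotients $(u^\kappa-u)/(\kappa-1)$ converge to $Zu$ in distributions. At $t=1$ they converge in $L^2$ to $\frac32\dot u(1)+x\partial_xu_0$, which is $O(\varepsilon)$ in $Y$. By (A.1),
$$\|Zu(t)\|_2\lesssim\varepsilon e^{C(t-1)}.$$
The corresponding operators $\widetilde Q$ converge to $Q$ in norm, so the limit solves (1.5).

Finally, $|D|^{-9/10}\chi(D)\Lambda$ is bounded on $L^2$. Integrating (1.3) and (1.5) in time, we obtain the bounds in $Y$. ∎
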